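# A Numerically Stable Depth Reduction for Arithmetic Programs of Polynomial Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the depth reduction of arithmetic programs need not cost numerical stability. Every division-free straight-line program with $s$ operations and degree $D$ can be rearranged into one with $O(s^3)$ operations and depth $O(\log s\log(sD))$. When the new program is run with $9\log_2(1/\varepsilon)+O(\log(sD))$ bits, its error at each input is at most the worst-case error of the original program at that input with unit roundoff $\varepsilon$. A randomized variant returns a complete list of intermediate results that the original program could have produced in the standard rounding model. For matrix recurrences, we prove that parallel prefix is backward stable for each output in essentially triple precision, and that the factor three is sharp. No condition number enters any of these results.

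**Key words.** Parallel algorithms, depth reduction, parallel prefix, rounding error analysis, backward stability

**AMS subject classifications.** 65G50, 65Y05, 68W10

## 1. Introduction

A long chain of dependent operations can profit from many processors only after it has been rearranged with the associative and distributive laws. These laws fail in floating point arithmetic, and so the error analysis of the sequential program is lost in the process.

In exact arithmetic such rearrangements are well understood. Kogge and Stone [14] solved linear recurrences in logarithmic depth by what is now called parallel prefix. Brent [2, 3] obtained logarithmic depth for arithmetic expressions, in which no intermediate result is used twice, and showed that his scheme is stable for expressions without division. For programs that do reuse their results, Hyafil [13] and then Valiant, Skyum, Berkowitz and Rackoff [22] proved that polynomial size and polynomial degree permit polylogarithmic depth. The construction in [22] keeps the size polynomial, see also Miller, Ramachandran and Kaltofen [17]. Some restriction on the degree is necessary, since depth $t$ only reaches degree $2^t$.

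The known results on rounding errors are much less favorable once results are reused and cancellation can occur. Sameh and Brent [20] bounded the backward error of a parallel triangular solver by a multiple of the squared condition number, whereas the bound for substitution contains no condition number. Higham [11] sharpened these estimates, but the dependence on conditioning remained. For recursive triangular inversion, Demmel, Dumitriu and Holtz [9] obtained a bound in which the exponent of the condition number grows with the dimension. Mathias [16] showed that parallel prefix can be far less accurate than the recurrence it replaces. Demmel [7] collected such examples as evidence of a trade-off between parallelism and numerical stability, see also the survey [10]. Exact arithmetic avoids the difficulty, but its word length grows linearly with the degree and with the spread of the input exponents. To our knowledge, it has remained open whether general depth reduction can preserve the accuracy of a program with only a constant factor more digits.

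In this paper we answer this question affirmatively for all division-free programs of polynomial degree. We attain the depth of [22] with a deterministic rearrangement for which, at every input and for every intermediate result,
$$
\text{parallel error with unit roundoff } u\ \le\ \text{worst-case sequential error with unit roundoff }\varepsilon,
$$
provided that $u\le\varepsilon^9/(sD)^{O(1)}$ (Theorem 4.13). After a small random perturbation, the computed numbers even form an admissible execution of the sequential program (Theorem 4.12). We obtain sharper statements, with work linear in $n$, for the model problem
$$
y_t=A_ty_{t-1},\qquad t=1,\dots,n,\qquad A_t\in\mathbb R^{d\times d},\quad n,d\ge2, \tag{1.1}
$$
see Theorems 4.5 and 4.9. Our main tool is a representation of the computed result as the *expected value* of exact results for randomly perturbed data.

In Section 2 we write a program as a short sequence of triangular systems, and Section 3 describes the parallel method. Section 4 is devoted to the rounding error analysis, first for linear problems and then for general programs. The examples in Section 5 show that our estimate for parallel prefix is sharp and that the choice of the rearrangement matters. Section 6 discusses the remaining limitations.

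## 2. Straight-line programs

We use the standard model of floating point arithmetic [8, 12],
$$
\mathrm{fl}(a\circ b)=(a\circ b)(1+e),\qquad |e|\le u,\qquad \circ\in\{+,-,\times\}. \tag{2.1}
$$
The real numbers $e$ are otherwise arbitrary, negation is exact, and there is no overflow or underflow. We write $\|\cdot\|$ for the maximum norm. Absolute values and inequalities of matrices are meant entrywise.

A program consists of real inputs, among which we count the constants, and of gates $g=1,\dots,s$, with $s\ge2$. Each gate applies one of $+,-,\times$ to two operands $a$ and $b$, which are inputs or earlier gates. Inputs have degree one. A sum or difference has degree $\max(\deg a,\deg b)$, and a product has degree $\deg a+\deg b$. The largest degree of a gate is denoted by $D$.

We fix arbitrary values of the inputs. For $\delta\in\mathbb C^s$ we define
$$
v_g(\delta):=c_g\,\big(v_a(\delta)\circ v_b(\delta)\big),\qquad c_g:=1+\delta_g, \tag{2.2}
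$$
where $v_a$ is the given value if $a$ is an input. The exact results are the numbers $v_g(0)$.

**Definition 2.1 (Trace, worst-case error).** An *$\varepsilon$-trace* of the program is a vector $v(\delta)=(v_g(\delta))_{g=1}^s$ with $\delta\in[-\varepsilon,\varepsilon]^s$. The *worst-case error* of the gate $g$ at the given input is
$$
\operatorname{err}_g(\varepsilon):=\max_{\delta\in[-\varepsilon,\varepsilon]^s}|v_g(\delta)-v_g(0)|.
$$

The $\varepsilon$-traces are exactly the executions allowed by (2.1) with unit roundoff $\varepsilon$. Any forward or backward error bound derived from this model therefore holds for all of them.

### 2.1. Triangular systems

We renumber the gates by nondecreasing degree, keeping the order among gates of equal degree, and we regard the inputs as preceding all gates. Operands then still precede their gate. We name the operands so that $b$ does not come after $a$, and write sums and differences as $\pm v_a\pm v_b$. In particular $\deg b\le\deg a$. The *stages* of the program are the sets
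$$
S_k:=\{g:\ 2^{k-1}<\deg g\le2^k\},\qquad k=0,\dots,\lceil\log_2D\rceil .
$$
If $g\in S_k$ is a product, then $\deg b\le 2^{k-1}$, so that $b\notin S_k$. This is the observation on which [13, 22] rest. It shows that on each stage (2.2) is a linear system
$$
v_{S_k}=Wv_{S_k}+f, \tag{2.3}
$$
where $W$ is strictly lower triangular, and the only values entering $W$ and $f$ are those of inputs and of earlier stages. The row of the gate $g\in S_k$ is as follows, all entries not listed being zero.

1. For a product, $W_{ga}=c_gv_b$ if $a\in S_k$, and $f_g=c_gv_av_b$ otherwise.
2. For a sum or difference of two inputs, $f_g=c_g(\pm v_a\pm v_b)$.
3. For a sum or difference in which $a=b$ is a gate, $W_{ga}=c_g(\pm1\pm1)$.
4. For any other sum or difference, $a$ is a gate in $S_k$ and $b$ strictly precedes $a$. Then $W_{ga}=\pm c_g$. In addition, $W_{gb}=\pm c_g$ if $b\in S_k$, and $f_g=\pm c_gv_b$ otherwise.

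Only rows of the fourth type contain two terms.

### 2.2. Elementary properties

We will also need perturbations of the individual entries. Let $\alpha$ be a vector with one complex component for each entry listed above. We denote by $v(\delta,\alpha)$ the result of solving the systems (2.3) one after the other, where each entry is formed from the values already obtained and is then multiplied by its factor $1+\alpha_\nu$. Thus $v(\delta,0)=v(\delta)$.

**Lemma 2.2.** *For fixed $\alpha$, the function $v_g(\delta,\alpha)$ is a polynomial in $\delta_1,\dots,\delta_g$ of degree at most $\deg g$ in each variable. Moreover, for $0<\varepsilon\le1$,*
$$
|v_g(\delta)|\le\frac2\varepsilon\operatorname{err}_g(\varepsilon)\qquad\text{for all }\delta\in[-\varepsilon,\varepsilon]^s. \tag{2.4}
$$

*Proof.* The degree in $\delta_g$ is at most one. The degree in an earlier variable is at most the maximum of the degrees of the operands for a sum, and at most their sum for a product. The first claim follows by induction. Taking $\delta_g=\varepsilon$ and all other components zero gives $\operatorname{err}_g(\varepsilon)\ge\varepsilon|v_g(0)|$. Together with $|v_g(\delta)|\le|v_g(0)|+\operatorname{err}_g(\varepsilon)$, this proves (2.4). ∎

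## 3. Parallel method

We solve (2.3) by the classical recursive inversion of triangular matrices, see [11]. For a set $J$ of consecutive gates in one stage, let $G_J:=(I-W_{JJ})^{-1}$. For a single gate $G_J=1$. If $J$ is split into a first part $J_1$ and a second part $J_2$, then
$$
G_J=\begin{pmatrix}G_{J_1}&0\\ G_{J_2}(W_{J_2J_1}G_{J_1})&G_{J_2}\end{pmatrix}. \tag{3.1}
$$
We adapt the splitting to the degrees. With
$$
J_{k,j}:=\{g:\ j2^k<\deg g\le(j+1)2^k\},
$$
we have $S_0=J_{0,0}$ and $S_{k+1}=J_{k,1}$, and each $J_{k,j}$ with $j\ge1$ lies in one stage. We split $J_{k,j}$ into $J_{k-1,2j}$ and $J_{k-1,2j+1}$, omitting the step if one part is empty. The sets $J_{0,j}$ are bisected down to single gates.

The *parallel method with parameter $\delta$* performs three steps for each stage:

1. Form $W$ and $f$ from the inputs and the computed values of the earlier stages.
2. Compute $G_{S_k}$ by (3.1).
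3. Compute $v_{S_k}=G_{S_k}f$.

Matrix products are formed by inner products with pairwise summation, and every operation is executed as soon as its operands are available. The numbers $c_g$ are needed only up to a relative error $u$. The method is itself a straight-line program, whose structure does not depend on the values of the inputs. We denote its floating point result by $\hat v$.

**Lemma 3.1.** *The parallel method has $O(s^3)$ operations and depth $O(\log s\log(sD))$.*

*Proof.* For parts of sizes $m_1$ and $m_2$, the cost of (3.1) is at most a constant times
$$
3m_1m_2(m_1+m_2)=(m_1+m_2)^3-m_1^3-m_2^3 .
$$
These terms telescope to at most $s^3$, and the other steps cost $O(s^2)$.

If an entry $W_{ga}=c_gv_b$ has $g,a\in J_{k,j}$, then $\deg b=\deg g-\deg a<2^k$. Hence the matrices $G_{J_{0,j}}$ require no gate values. They can all be computed in depth $O(\log^2s)$, and so can the values on $S_0$ and $S_1$.

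Now let $k\ge1$, and suppose that we know $G_{J_{k-1,j}}$ for all $j\ge1$ and all values of degree at most $2^k$. One simultaneous application of (3.1) gives $G_{J_{k,j}}$ for all $j\ge1$, and one further product gives the values on $S_{k+1}$. Such a round has depth $O(\log s)$, and there are at most $\lceil\log_2D\rceil$ rounds. ∎

For the model problem (1.1) we use parallel prefix in the form of Brent and Kung [4]. One first multiplies the matrices over all dyadic intervals along a binary tree, and then sets
$$
y_t=(A_t\cdots A_{t-2^k+1})\,y_{t-2^k}, \tag{3.2}
$$
where $2^k$ is the largest power of two dividing $t$. This takes $O(nd^3)$ operations and depth $O(\log n\log d)$. Each $y_t$ is thereby evaluated as a parenthesized product of $A_t,\dots,A_1,y_0$, whose tree has height at most $2\lfloor\log_2n\rfloor+1$.

## 4. Rounding error analysis

In a computed inner product of length $m$, each term is multiplied by at most $m$ factors $1+e$ from (2.1), see [12, Section 3.1]. The entries of the computed products $PQ$ and $P(WQ)$ thus have the form
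$$
\sum_kP_{ik}Q_{kj}(1+e_{ikj})\qquad\text{and}\qquad\sum_{k,l}P_{ik}W_{kl}Q_{lj}(1+e_{iklj}). \tag{4.1}
$$
The numbers $e_{ikj}$ and $e_{iklj}$ are determined by the relative errors of the individual operations alone. Since we will later scale them by a complex parameter, we introduce the following notion.

**Definition 4.1 ($\gamma$-evaluation).** A *$\gamma$-evaluation* of a formula built from such products is obtained by replacing each product by (4.1), with complex numbers $e_{ikj}$, $e_{iklj}$ of modulus at most $\gamma$.

For $mu\le1$ we have $(1+u)^m-1\le2mu$. A floating point product of matrices of dimensions at most $m$ is therefore a real $\gamma$-evaluation with $\gamma=2mu$. The same is true for the solution of a triangular system of size at most $m$ by (3.1) and a final matrix-vector product.

### 4.1. Linear analysis

In general, the errors in (4.1) cannot be produced by scaling rows and columns. The next lemma shows that they can be produced in this way on average. All random variables in this subsection take finitely many values, and they serve only for the analysis.

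**Lemma 4.2.** *Let $e_{ikj}\in\mathbb C$ with $|e_{ikj}|\le\gamma$, where the pair $(k,j)$ takes at most $N$ values, and let $\tau>0$ satisfy $\tau^3\ge N\gamma$. Then there are random variables $\xi_i,\xi'_k,\xi''_j$, each with mean one and within distance $\tau$ of one, such that*
$$
\mathbb E[\xi_i\xi'_k\xi''_j]=1+e_{ikj}\qquad\text{for all }i,k,j.
$$
*They are real if the $e_{ikj}$ are real.*

*Proof.* With independent uniform signs $\sigma'_k,\sigma''_j\in\{-1,1\}$ we set
$$
\xi'_k:=1+\tau\sigma'_k,\qquad\xi''_j:=1+\tau\sigma''_j,\qquad\xi_i:=1+\tau^{-2}\sum_{k,j}e_{ikj}\sigma'_k\sigma''_j .
$$
All means equal one, and $|\xi_i-1|\le N\gamma/\tau^2\le\tau$. Furthermore $\mathbb E[\xi'_k\xi''_j]=1$, while $\mathbb E[\xi'_k\xi''_j\sigma'_{p}\sigma''_{q}]$ equals $\tau^2$ for $(p,q)=(k,j)$ and vanishes otherwise. This gives the identity. ∎

For given $\tau$, we call a product of at most $p$ numbers within distance $\tau$ of one a *$p$-factor*. It differs from one by at most $(1+\tau)^p-1$. In the next two lemmas, all factors are real if the evaluation is real.

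**Lemma 4.3.** *Let $\hat P$ be a $\gamma$-evaluation of a product $A_n\cdots A_0$ of matrices of dimensions at most $d$, along a tree of height at most $H$. If $\tau^3\ge d^2\gamma$, then*
$$
\hat P=\mathbb E[Z_nA_nZ_{n-1}\cdots Z_0A_0Z_{-1}]
$$
*with random diagonal matrices $Z_t$. The diagonal entries of $Z_n$ and $Z_{-1}$ are $H$-factors, and those of the other $Z_t$ are $2H$-factors.*

*Proof.* We use induction on $H$, the case of a single matrix being trivial. Let $\hat P_2$ and $\hat P_1$ be the two operands of the last multiplication. By Lemma 4.2,
$$
\hat P=\mathbb E[\Xi\hat P_2\Xi'\hat P_1\Xi''],
$$
where $\Xi,\Xi',\Xi''$ are diagonal with entries $\xi_i,\xi'_k,\xi''_j$. We insert the representations of $\hat P_1$ and $\hat P_2$, chosen independently of each other and of $(\Xi,\Xi',\Xi'')$. The two outer diagonal matrices each gain one factor, and the one at the junction has at most $2(H-1)+1$ factors. ∎

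The same argument applies to recursive inversion.

**Lemma 4.4.** *Let $W$ be strictly lower triangular of size $m$. Let $\hat y$ be a $\gamma$-evaluation of $y=Gf$, where $G=(I-W)^{-1}$ is formed by (3.1) along a tree of height at most $H$. If $m^3\gamma\le\tau^3\le1$, then for each index $i$*
$$
\hat y_i=\mathbb E\big[((I-\tilde W)^{-1}\tilde f)_i\big],
$$
*where the entries of $\tilde W$ and $\tilde f$ are those of $W$ and $f$ multiplied by random $(3H+1)$-factors. These factors depend on $i$ and on the errors in (4.1), but not on $W$ and $f$.*

*Proof.* We first show by induction on $H$ that the evaluated inverse satisfies
$$
\hat G=\mathbb E[X(I-W')^{-1}Y]. \tag{4.2}
$$
Here $X$ and $Y$ are diagonal with $H$-factors as diagonal entries, and $W'$ arises from $W$ by multiplying its entries by $2H$-factors. For a single index there is nothing to prove.

Let $F_\nu=X_\nu(I-W'_\nu)^{-1}Y_\nu$, $\nu=1,2$, be independent representations for the two parts $J_1$ and $J_2$. We apply Lemma 4.2 to the errors $e_{iklj}$ of the off-diagonal block, with $(k,l)$ as the middle index and with new independent signs. We put $V_{kl}:=\xi'_{kl}W_{kl}$ for $k\in J_2$ and $l\in J_1$, and
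$$
X:=\begin{pmatrix}X_1&0\\0&\Xi X_2\end{pmatrix},\qquad
W':=\begin{pmatrix}W'_1&0\\Y_2VX_1&W'_2\end{pmatrix},\qquad
Y:=\begin{pmatrix}Y_1\Xi''&0\\0&Y_2\end{pmatrix}.
$$
The numbers of factors are as claimed, and
$$
X(I-W')^{-1}Y=\begin{pmatrix}F_1\Xi''&0\\ \Xi F_2VF_1\Xi''&\Xi F_2\end{pmatrix}.
$$
By independence, the diagonal blocks have the means $\hat G_{J_1}$ and $\hat G_{J_2}$. The mean of the off-diagonal block is the second expression in (4.1), with $P=\hat G_{J_2}$ and $Q=\hat G_{J_1}$. This proves (4.2).

Finally, $\hat y_i=\sum_j\hat G_{ij}f_j(1+e_{ij})$ with $|e_{ij}|\le\gamma\le\tau$. Setting $f'_j:=Y_{jj}(1+e_{ij})f_j$, we obtain
$$
\hat y_i=\mathbb E\big[X_{ii}((I-W')^{-1}f')_i\big].
$$
Multiplying the $i$-th row of $W'$ and $f'$ by $X_{ii}$ multiplies the $i$-th component of the solution by $X_{ii}$. This defines $\tilde W$ and $\tilde f$. ∎

These representations already give deterministic backward error bounds for the two classical algorithms.

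**Theorem 4.5.** *In the model (2.1), the following statements hold for all real data.*

*(i) Let $\hat y$ be the computed product $A_n\cdots A_1y_0$ for any parenthesization of height $H$, and let $\tau:=d(2u)^{1/3}\le1$. For each index $i$ there are diagonal matrices $Z_t$ such that*
$$
\hat y_i=(Z_nA_n\cdots Z_1A_1Z_0y_0)_i,\qquad|Z_t-I|\le\big((1+\tau)^{3H}-1\big)I .
$$

*(ii) Let $\hat y$ be the solution of a system $(I-W)y=f$ of size $m$, computed by recursive inversion of height $H$, and let $\tau:=(2m^4u)^{1/3}\le1$. Each $\hat y_i$ is the $i$-th component of the exact solution for data that differ from $W$ and $f$ by entrywise relative perturbations of size at most $(1+\tau)^{3H+1}-1$.*

*Proof.* We apply Lemma 4.3 with $A_0=y_0$, merging the scalar $Z_{-1}$ into $Z_0$, or Lemma 4.4, respectively. In both cases $\hat y_i$ is an average of values of a continuous real function on the box of admissible perturbations. The range of this function is an interval, and hence contains $\hat y_i$. ∎

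For small $u$, each output of parallel prefix thus has componentwise backward error $O(d\,u^{1/3}\log n)$. Third powers of condition numbers are familiar from the forward error estimates that follow from [11, 16, 20]. Theorem 4.5 needs no assumption on conditioning and neglects no higher order terms.

### 4.2. Perturbation analysis

The perturbation in Theorem 4.5 depends on the output. This prevents us from composing the stages, since each stage uses many outputs of the earlier ones. We remove the dependence by moving to a nearby point at which all outputs are well conditioned.

**Definition 4.6 (Regular point).** A point $\delta\in\mathbb R^m$ is *$r$-regular* for a family of polynomials if each member $p$ satisfies
$$
|p(\delta+z)-p(\delta)|\le\frac{\|z\|}{r}\,|p(\delta)|\qquad\text{for all }z\in\mathbb C^m\text{ with }\|z\|\le r. \tag{4.3}
$$

An $r$-regular point is also regular for every smaller radius. The principle that randomly perturbed problems are well conditioned is well established [5, 6, 21], and it is used algorithmically for example in [1]. Random relative perturbations of all operations also occur in Monte Carlo arithmetic [18]. We need a version that controls a full complex neighborhood, and we derive it using the Mahler measure [15].

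**Lemma 4.7.** *Consider at most $m$ polynomials in $m$ variables, of degree at most $D\ge1$ in each variable. Let $\delta$ be uniformly distributed on $[-\varepsilon,\varepsilon]^m$, and let $0<\eta<1$. With probability at least $1-\eta$, the point $\delta$ is $r$-regular for*
$$
r:=\frac{\varepsilon\eta}{16m^3D^2}.
$$

*Proof.* We may discard zero polynomials. Let $R:=\varepsilon\eta/(2m^2D)$, and let $\omega$ be uniform on the unit circle.

We begin with a nonzero polynomial $q$ in one variable, with at most $D$ roots $t_\nu$. Jensen's formula gives
$$
\mathbb E_\omega\log|t+R\omega-t_\nu|=\log\max(R,|t-t_\nu|).
$$
Since $|t+z-t_\nu|\le(1+|z|/R)\max(R,|t-t_\nu|)$, it follows that
$$
\log|q(t+z)|\le\mathbb E_\omega\log|q(t+R\omega)|+\frac{D|z|}R. \tag{4.4}
$$
If $t$ is uniform on $[-\varepsilon,\varepsilon]$, the same formula yields
$$
\mathbb E_{t,\omega}\log\frac{|q(t+R\omega)|}{|q(t)|}
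=\sum_\nu\mathbb E_t\log^+\frac R{|t-t_\nu|}
\le\frac D{2\varepsilon}\int_{-R}^R\log\frac R{|x|}\,\mathrm dx=\frac{DR}\varepsilon. \tag{4.5}
$$

Now let $\omega$ have $m$ independent uniform components, and define for each $p$ in the family
$$
L_p(\delta):=\mathbb E_\omega\log|p(\delta+R\omega)|-\log|p(\delta)|.
$$
The logarithm of the modulus of a nonzero polynomial is integrable over any product of intervals and circles. We can therefore apply (4.4) and (4.5) to one variable after the other, and obtain
$$
\log|p(\delta+z)|\le\log|p(\delta)|+L_p(\delta)+\frac{mD\|z\|}R,\qquad
\mathbb E_\delta L_p\le\frac{mDR}\varepsilon=\frac\eta{2m}.
$$
The first inequality with $z=0$ shows that $L_p\ge0$. By Markov's inequality, with probability at least $1-\eta$ we have $L_p\le1/2$ for all $p$.

In this event, $|p(\delta+z)|\le3|p(\delta)|$ for $\|z\|\le R/(2mD)=4r$. Hence $|p(\delta+z)-p(\delta)|\le4|p(\delta)|$ for these $z$. The Schwarz lemma on each complex line through $\delta$ gives (4.3). ∎

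To obtain error bounds that are linear in $u$, we need one more application of the Schwarz lemma.

**Lemma 4.8.** *Let $0<\theta\le1$ and $c\in\mathbb C$. If a polynomial $p$ satisfies $|p(\lambda)-c|\le|c|/2$ for all complex $\lambda$ with $|\lambda|\le2/\theta$, then $|p(1)-p(0)|\le\theta|p(0)|$.*

*Proof.* On this disc we have $|p(\lambda)-p(0)|\le|c|\le2|p(0)|$, and the left hand side vanishes at $\lambda=0$. The Schwarz lemma gives the claim. ∎

We can now make parallel prefix backward stable for the whole trajectory. Let $M:=(n+1)d$. For $\delta=(\delta_0,\dots,\delta_n)\in\mathbb R^M$ we put $C_t:=I+\operatorname{diag}(\delta_t)$.

**Theorem 4.9.** *Let $0<\varepsilon\le1/2$, $0<\eta<1$ and $H:=2\lfloor\log_2n\rfloor+2$. Draw $\delta$ uniformly from $[-\varepsilon/4,\varepsilon/4]^M$. Form $C_0y_0$ and the matrices $C_tA_t$, and apply (3.2) to them, all with unit roundoff*
$$
u\le2^{-36}\varepsilon^4\eta^3(Hd)^{-3}M^{-9}.
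$$
*Then with probability at least $1-\eta$ the computed vectors satisfy $|\hat y_0-y_0|\le\varepsilon|y_0|$ and*
$$
\hat y_t=(A_t+\Delta A_t)\hat y_{t-1},\qquad|\Delta A_t|\le\varepsilon|A_t|,\qquad t=1,\dots,n.
$$

*Proof.* The $M$ components of the vectors $y_t(\delta):=C_tA_t\cdots C_1A_1C_0y_0$ have degree at most one in each variable. By Lemma 4.7, with probability at least $1-\eta$ the point $\delta$ is $r$-regular for them, where $r=\varepsilon\eta/(64M^3)$. We assume that this is the case.

The vector $\hat y_t$ is a $2du$-evaluation of the product $y_t(\delta)$ along a tree of height at most $H$. Since $d\ge2$, this includes the rounding of the entries of $C_t$. We multiply all errors of this evaluation by $\lambda\in\mathbb C$ and call the result $p_t(\lambda)$. It is a polynomial in $\lambda$ with $p_t(0)=y_t(\delta)$ and $p_t(1)=\hat y_t$.

Let $\theta:=\varepsilon/8$ and $\tau:=r/(20H)$. The assumption on $u$ implies $d^2(2/\theta)2du\le\tau^3$. For $|\lambda|\le2/\theta$ we apply Lemma 4.3, merge each diagonal matrix into the adjacent $C_t$, and merge the outer scalar into $C_0$. This gives $p_t(\lambda)=\mathbb E\,y_t(\tilde\delta)$, where each $1+\tilde\delta_\nu$ is $1+\delta_\nu$ times a $5H$-factor. Hence
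$$
\|\tilde\delta-\delta\|\le\tfrac98\big(\exp(r/4)-1\big)\le r/2,
$$
and (4.3) yields $|p_t(\lambda)-y_t(\delta)|\le|y_t(\delta)|/2$.

By Lemma 4.8, $\hat y_t=\Theta_ty_t(\delta)$ with a real diagonal matrix satisfying $|\Theta_t-I|\le\theta I$. Thus $\hat y_0=\Theta_0C_0y_0$ and $\hat y_t=\Theta_tC_tA_t\Theta_{t-1}^{-1}\hat y_{t-1}$. The claim follows from $(1+\theta)(1+\varepsilon/4)/(1-\theta)\le1+\varepsilon$. ∎

This covers in particular the Sturm sequences studied in [7, 16]. For
$$
A_t=\begin{pmatrix}a_t&-b_{t-1}^2\\1&0\end{pmatrix},\qquad y_0=\begin{pmatrix}1\\0\end{pmatrix},
$$
the first components of the $\hat y_t$ are, up to a common positive factor, the exact leading principal minors of a single symmetric tridiagonal matrix. Its entries differ from $a_t$ and $b_t$ by relative amounts at most $\varepsilon$.

### 4.3. Analysis of the full method

We return to general programs. From now on, regularity refers to the polynomials $v_1,\dots,v_s$. Lemma 4.4 perturbs the two terms of a sum separately, whereas a trace only permits a perturbation of their sum. Near a regular point, the first kind of perturbation can be converted into the second.

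**Lemma 4.10.** *Let $\delta$ be $r$-regular, with $\|\delta\|\le1/2$ and $r\le1/2$, and let $\|\alpha\|\le\rho:=r^2/80$. Then*
$$
v(\delta,\alpha)=v(\delta')\qquad\text{for some }\delta'\text{ with }\|\delta'-\delta\|\le\frac{40\|\alpha\|}r\le\frac r2,
$$
*and $\delta'$ is real if $\alpha$ is real. In particular,*
$$
|v_g(\delta,\alpha)-v_g(\delta)|\le\tfrac12|v_g(\delta)|\qquad\text{for all }g. \tag{4.6}
$$

*Proof.* Suppose that $\delta'_1,\dots,\delta'_{g-1}$ have been found, and let $\zeta:=(\delta'_1,\dots,\delta'_{g-1},\delta_g,\dots,\delta_s)$. We claim that
$$
v_g(\delta,\alpha)=(1+\phi)v_g(\zeta)\qquad\text{with }|\phi|\le25\|\alpha\|/r. \tag{4.7}
$$
This is clear if the row of $g$ contains only one term.

Otherwise the row is of the fourth type, and $v_g(\zeta)=t_1+t_2$ with $t_1=\pm c_gv_a(\zeta)$ and $t_2=\pm c_gv_b(\zeta)$. Let $\zeta^+$ arise from $\zeta$ by adding $r/2$ to the component $a$. Since $b$ strictly precedes $a$, this does not change $t_2$, and so
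$$
v_g(\zeta^+)-v_g(\zeta)=\frac r2\,\frac{t_1}{1+\zeta_a},\qquad|\zeta_a|\le\frac34 .
$$
On the other hand, $\|\zeta-\delta\|\le r/2$ and $\|\zeta^+-\delta\|\le r$, so that (4.3) gives
$$
|v_g(\zeta^+)-v_g(\zeta)|\le\tfrac32|v_g(\delta)|\le3|v_g(\zeta)|.
$$
It follows that $|t_1|\le12|v_g(\zeta)|/r$, and hence $|t_1|+|t_2|\le25|v_g(\zeta)|/r$. Since $|v_g(\delta,\alpha)-v_g(\zeta)|\le\|\alpha\|(|t_1|+|t_2|)$, we obtain (4.7), with $\phi=0$ if $v_g(\zeta)=0$.

We now define $\delta'_g$ by $1+\delta'_g=(1+\delta_g)(1+\phi)$. Then $|\delta'_g-\delta_g|\le\frac32|\phi|\le40\|\alpha\|/r$, which completes the induction. The estimate (4.6) follows from (4.3). ∎

A forward analysis would lose a power of $1/r$ in each of the $O(\log D)$ stages. The next lemma avoids this loss by treating the errors of one stage as perturbations of the entries of the later ones.

**Lemma 4.11.** *Let $\delta$ be $r$-regular, with $\|\delta\|\le1/2$ and $r\le1/2$, and let $u\le2^{-41}s^{-7}r^8$. For every choice of the errors in (2.1), the result of the parallel method with parameter $\delta$ satisfies*
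$$
\hat v=v(\delta')\qquad\text{for some real }\delta'\text{ with }\|\delta'-\delta\|\le2^{39}s^7r^{-7}u\le r/4 .
$$

*Proof.* We put
$$
\rho:=\frac{r^2}{80},\qquad\theta:=2^{32}s^7r^{-6}u,\qquad\tau:=\frac{r^2}{1024\,s}.
$$
Then $\theta\le2^{-9}r^2$, and we have
$$
3\theta\le\frac\rho2,\qquad 3s\tau\le\frac\rho4,\qquad s^3\cdot\frac2\theta\cdot2su=\tau^3,\qquad\frac{(1+\theta)(1+u)^3}{1-\theta}\le1+3\theta. \tag{4.8}
$$
We construct, stage by stage, a real vector $\alpha$ with $\|\alpha\|\le3\theta$ such that
$$
\hat v_g=(1+\theta_g)\,v_g(\delta,\alpha),\qquad|\theta_g|\le\theta. \tag{4.9}
$$
Components of $\alpha$ that have not yet been chosen are set to zero. They do not affect the earlier stages.

Suppose that (4.9) holds on all stages before $S_k$, and let $\hat W$ and $\hat f$ be the computed data of the stage $S_k$. Each of their entries contains at most two computed gate values as factors. It also carries at most three rounding errors, including the one in $c_g$. We can therefore choose the components of $\alpha$ for this stage, of modulus at most $(1+\theta)^2(1+u)^3-1\le3\theta$, so that $\hat W$ and $\hat f$ are exactly the data that define $v_{S_k}(\delta,\alpha)$.

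The vector $\hat v_{S_k}$ is a $2su$-evaluation of $(I-\hat W)^{-1}\hat f$. We keep $\hat W$ and $\hat f$ fixed, multiply all errors of this evaluation by $\lambda\in\mathbb C$, and call the component $g$ of the result $p_g(\lambda)$. This is a polynomial with
$$
p_g(0)=v_g(\delta,\alpha),\qquad p_g(1)=\hat v_g .
$$
The tree has height at most $s-1$. For $|\lambda|\le2/\theta$, Lemma 4.4 and (4.8) show that $p_g(\lambda)=\mathbb E\,v_g(\delta,\tilde\alpha)$, where $\tilde\alpha$ differs from $\alpha$ only on the stage $S_k$, and
$$
\|\tilde\alpha\|\le(1+3\theta)(1+\tau)^{3s}-1\le(1+\rho/2)\exp(\rho/4)-1\le\rho .
$$
By (4.6) we have $|p_g(\lambda)-v_g(\delta)|\le|v_g(\delta)|/2$. Lemma 4.8 now gives (4.9) on $S_k$, with the same $\theta$ as on the earlier stages.

It remains to express $\hat v$ as a trace. On each stage, (4.9) implies
$$
\hat v_g=(1+\theta_g)\Big(\sum_h\frac{\hat W_{gh}\hat v_h}{1+\theta_h}+\hat f_g\Big).
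$$
The entries of $\hat W$ and $\hat f$ are formed from $\hat v$ itself with at most three rounding errors. By the last inequality in (4.8), we conclude that $\hat v=v(\delta,\beta)$ for a real vector $\beta$ with $\|\beta\|\le3\theta$. Lemma 4.10 yields $\hat v=v(\delta')$ with $\|\delta'-\delta\|\le120\,\theta/r\le2^{39}s^7r^{-7}u$. ∎

We are now in a position to prove the two main results.

**Theorem 4.12 (Parallel computation of a trace).** *Let $0<\varepsilon\le1/2$ and $0<\eta<1$. Draw $\delta$ uniformly from $[-\varepsilon/2,\varepsilon/2]^s$, and run the parallel method with parameter $\delta$ and unit roundoff*
$$
u\le2^{-81}(\varepsilon\eta)^8s^{-31}D^{-16}.
$$
*For every input, with probability at least $1-\eta$, the result $\hat v$ is an $\varepsilon$-trace of the original program for every choice of the errors in (2.1).*

*Proof.* By Lemmas 2.2 and 4.7, with probability at least $1-\eta$ the point $\delta$ is $r$-regular for $r=\varepsilon\eta/(32s^3D^2)$. The assumption on $u$ is then that of Lemma 4.11. Hence $\hat v=v(\delta')$ with $\|\delta'\|\le\varepsilon/2+r/4\le\varepsilon$. ∎

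The point $\delta=0$ need not be regular. We can nevertheless reach it by interpolation from regular points, and this removes the randomness from the algorithm.

**Theorem 4.13 (Stable depth reduction).** *Let $0<\varepsilon\le1/2$ and*
$$
u\le u_0:=2^{-97}\varepsilon^9s^{-48}D^{-33}.
$$
*The parallel method with $\delta=0$ has $O(s^3)$ operations and depth $O(\log s\log(sD))$. For every input, every choice of the errors in (2.1) and every gate $g$, its result satisfies*
$$
|\hat v_g-v_g(0)|\le\frac u{u_0}\operatorname{err}_g(\varepsilon)\le\operatorname{err}_g(\varepsilon).
$$

*Proof.* The cost was determined in Lemma 3.1. We freeze the relative errors $e$ of all operations of the given run. Let $\Phi_g(\delta)$ be the result of the parallel method with parameter $\delta$ and with these same errors. Then $\Phi_g(0)=\hat v_g$.

By Lemma 4.4, $\Phi_g$ is an average of components of exact solutions of (2.3). In these systems, the entries are formed from the $\Phi_h$ of the earlier stages and are multiplied by constants independent of $\delta$. The induction in Lemma 2.2 therefore shows that $\Phi_g$ is a polynomial of degree at most $\deg g$ in each variable. Thus $\Psi:=\Phi_g-v_g$ has total degree at most $sD$.

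Let $N$ be the even integer with $sD<N\le sD+2$, so that $N\le2sD$. Let $t_1,\dots,t_N$ be the zeros of the Chebyshev polynomial $T_N$. We have $|t_j|\ge\sin(\pi/(2N))\ge1/N$ and $|T_N'(t_j)|\ge N$. The Lagrange polynomials for these nodes therefore satisfy
$$
|\ell_j(0)|=\frac{|T_N(0)|}{|t_j|\,|T_N'(t_j)|}\le1 .
$$
Interpolating $t\mapsto\Psi(tw)$, we obtain for every $w\in\mathbb R^s$
$$
|\Psi(0)|\le\sum_{j=1}^N|\Psi(t_jw)|. \tag{4.10}
$$

If $w$ is uniform on $[-\varepsilon,\varepsilon]^s$, then $t_jw$ is uniform on a centered cube of half-width at least $\varepsilon/N$. We apply Lemma 4.7 with $\eta=1/(2N)$ to each of these $N$ points. By a union bound, there is a $w\in[-\varepsilon,\varepsilon]^s$ for which all the points $t_jw$ are $r$-regular, where
$$
r:=\frac\varepsilon{128s^5D^4}\le\frac\varepsilon{32N^2s^3D^2}.
$$
Since $u_0\le2^{-41}s^{-7}r^8$, Lemma 4.11 applies at each of these points, in particular to the frozen errors. Together with (4.3) and (2.4), it gives
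$$
|\Psi(t_jw)|\le2^{39}s^7r^{-8}u\,|v_g(t_jw)|\le2^{96}s^{47}D^{32}\varepsilon^{-9}u\operatorname{err}_g(\varepsilon).
$$
Inserting this into (4.10) and using $N\le2sD$ proves the theorem. ∎

**Remark 4.14.** Theorem 4.13 compares the two programs input by input. It therefore preserves special properties such as high relative accuracy in the sense of [8], on any set of inputs where the original program has them.

If $\varepsilon$ is the working precision and $sD\le\varepsilon^{-O(1)}$, then $u_0\ge\varepsilon^{O(1)}$. On a machine with IEEE arithmetic, such a precision can be simulated with a fixed number of words and a fixed number of operations per gate [19]. The bounds of Lemma 3.1 then also hold when we count operations in working precision.

## 5. Examples

Our first example shows that Theorem 4.5(i) has the best possible exponent. We take $n=5$, $d=2$ and
$$
A_1=A_3=A_5=\begin{pmatrix}1&-1\\0&0\end{pmatrix},\qquad
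A_2=A_4=\begin{pmatrix}1&0\\1&0\end{pmatrix},\qquad
y_0=\begin{pmatrix}1\\1\end{pmatrix}.
$$
Parallel prefix forms the product $(A_4A_3)(A_2A_1)$, whose exact value is zero. Let the first multiplication in its $(1,1)$ entry have the error $e=u$, and let all other operations be exact, as (2.1) permits. Then (3.2) gives
$$
\hat y_1=\hat y_2=\hat y_3=0,\qquad\hat y_4=\hat y_5=(u,0)^\top .
$$
Now perturb all entries of the data by relative amounts at most $\varepsilon\le1$. Each of $A_1y_0$, $A_3A_2$ and $A_5A_4$ then has at most one nonzero entry, of modulus at most $(1+\varepsilon)^2-(1-\varepsilon)^2=4\varepsilon$. The first component of the exact $y_5$ is therefore at most $64\varepsilon^3$ in modulus. Hence the backward error of the computed component is at least $u^{1/3}/4$.

In the same run we have $\hat y_3=0$ and $\hat y_4\ne0$. No perturbation of $A_4$ explains both vectors, however small $u$ is. The scaling by the matrices $C_t$ thus cannot simply be omitted from Theorem 4.9.

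Our second example shows that Theorem 4.13 does not hold for every depth reduction. Consider the program that computes $w=x-1$ and then $w^2,\dots,w^n$ by repeated multiplication by $w$, so that $s=D=n$. At $x=2$ its worst-case error is $(1+\varepsilon)^{2n-1}-1$, which is less than $7$ for $\varepsilon\le1/n$.

The usual form of the construction in [22] computes the homogeneous components of the result separately and then adds them. One of these components is $x^n=2^n$, and a single rounding error in it changes the result by $2^nu$. To match the sequential error, this rearrangement needs at least $n-3$ bits. For $\varepsilon=1/n$, the method of Section 3 needs $O(\log n)$ bits.

## 6. Conclusions

For division-free programs of polynomial degree, the price of polylogarithmic depth in terms of numerical stability is at most a constant factor in the number of digits, plus a logarithmic term. This holds at every input, regardless of conditioning and scaling. For parallel prefix the exact factor is three when the outputs are considered one at a time. With a random diagonal scaling, a factor four suffices for the whole trajectory.

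Our analysis does not cover general divisions or branches, and it assumes an exponent range large enough for the rearranged program. The constants in Theorems 4.12 and 4.13 have not been optimized and are too large to guide an implementation. We do not know the smallest possible factor for general programs, nor whether a complete trace can be computed deterministically at the cost achieved in Theorem 4.12.
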